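\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZO}{\{0,1\}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LS}{\mathsf{LagSum}}
\newcommand{\len}{\mathsf{len}}
\newcommand{\drop}{\mathsf{drop}}
\newcommand{\pred}{\mathsf{pred}}

\title{The computational power of address arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a factor of $(\log\log n)^2$, the price which a pointer machine pays for simulating a random-access machine (RAM) online. We first construct a binary language that is decided in real time by a RAM whose only arithmetic operation is addition, and whose numbers are $O(n)$ on inputs of length $n$.

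We then define \emph{rewritable scaffolds}, which resemble the scaffolds of Loff, Moreira and Reis, and prove a lower bound for this model which assumes nothing about how the data are represented.

From it we deduce that: (1) an online pointer machine needs time $\Omega(n\log n/(\log\log n)^2)$ for our language, even with randomness and arbitrary operations on words of polylogarithmic length, whereas time $O(n\log n)$ suffices; (2) Sch\"onhage's storage modification machines, and hence successor RAMs, cannot simulate RAMs with addition in real time; and (3) the real-time separation persists for machines which answer only at the end of the input.
\end{abstract}

\tableofcontents

\section{Introduction}

There are two classical ways of organising the memory of a sequential computer. In a random-access machine \cite{CR73}, cells have numerical addresses, and addresses may be computed. In a pointer machine \cite{KU58,Sch80,Tar79,BA95}, memory is a graph, and a node can only be reached by following an edge. A pointer machine can keep the memory of a RAM in a binary tree, and so simulate it with logarithmic slowdown, and it is natural to believe that some slowdown is unavoidable.

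Pointer machines are, however, stronger than they look. Sch\"onhage \cite{Sch80} showed that his version, the \emph{storage modification machine}, simulates multidimensional Turing machines in real time and multiplies integers in linear time. He also showed that it is real-time equivalent to a RAM whose only arithmetic operation is the successor. His equivalence stops short of the usual RAM, which can add, and so it leaves the following questions:

\begin{center}\em
Is there a language which a RAM with addition and logarithmic word size\\ decides in real time, and a pointer machine does not?

\medskip
If so, how much slower must the pointer machine be?
\end{center}

To our knowledge, no unbounded slowdown had been proven. The closest result is that of Ben-Amram and Galil \cite{BG92}, who studied the cost of random access for machines which read, store and write whole items of some data type. When the type is \emph{incompressible}, simulating $t$ steps on $s$ cells online takes time $\Omega(t\log s)$. This does not separate the machines on a finite input alphabet. There, merely reading an address takes $\log s$ steps, which is enough time to walk down a tree.

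There are also strong pointer-machine lower bounds for particular data structures, such as those for nearest common ancestors \cite{HT84} and range reporting \cite{Cha90}. These require an item to be represented by a node, which must be visited if the item is to be reported. A machine which only has to accept or reject is under no such obligation, and may store its input in any encoded form. Cell-probe lower bounds \cite{FS89,Lar12,Ko26} do allow for arbitrary encodings, but they apply to the RAM as well, and so cannot tell the two machines apart.

A related model appears in the work of Loff, Moreira and Reis \cite{LMR20}, who characterised parsing expression grammars by \emph{scaffolding automata}. Such an automaton keeps all it knows in a graph of bounded out-degree, its \emph{scaffold}, and sees only a small neighbourhood of one node at each step. What it can do in real time is then a question about what its neighbourhoods can hold. A neighbourhood of radius $w$ can hold $2^w$ input bits, and they use this to separate scaffolding automata from online Turing machines \cite[\S5.3]{LMR20}.\footnote{Kolmogorov machines had been separated from Turing machines in real time by Grigoriev \cite{Gri76}. Recently, Kim and Park \cite{KP26} proved lower bounds for scaffolding automata by simulating them in the cell-probe model.} Small neighbourhoods also play a part in our lower bound. Our language has queries of $O(w)$ bits, each of which refers to $w$ earlier values, and there are too few small neighbourhoods for even two of these values to be typically found in the same one.

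The main work is to give a meaning to ``found'' when the values may be encoded. We do so by looking only at which nodes are read by which queries, through the notion of a \emph{tie} (Definition~\ref{def:tie}). The arguments on either side of this notion adapt known ones. Ties are counted in the way Chazelle \cite{Cha90} counts nearby pairs of reported points. In the absence of ties, the memory behaves like a locally decodable code, and we use the disjoint decoding sets and random sampling of Katz and Trevisan \cite{KT00}. This is done separately in each epoch of a chronogram \cite{FS89}. The combination of epochs with cell sampling \cite{PTW10}, and the use of values which are longer than queries, follow Larsen \cite{Lar12}.

\medskip
Section~\ref{sec:prelim} defines the machines. Section~\ref{sec:examples} passes through two easy problems on the way to our language, $\LS$, and shows that a RAM decides it in real time. In Section~\ref{sec:scaffolds} we introduce rewritable scaffolds and prove our main lower bound. Section~\ref{sec:applications} draws the following conclusions.

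\begin{itemize}
\item Every online pointer machine for $\LS$ takes time $\Omega(n\log n/(\log\log n)^2)$. This answers the first question, and answers the second up to a factor of $(\log\log n)^2$. The machine may do any arithmetic it likes on its data words, so what it lacks is precisely the ability to use a number as an address.
\item Replacing successor by addition strictly enlarges the class of languages which a RAM decides in real time, and the class it decides online in linear time.
\item A pointer machine which answers only after an end marker must sometimes spend $\Omega(\log n/(\log\log n)^2)$ steps on a single symbol.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Since we want a separation, we will make the pointer machine strong and the RAM weak.

\paragraph{Notation.} We write $[n)=\{0,\dots,n-1\}$, and logarithms are in base $2$. A missing edge is denoted by $\bot$.

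\begin{definition}
A machine decides a language $L\subseteq\ZO^+$ \emph{online} if, after reading each input symbol and before reading the next, it outputs a \emph{verdict} saying whether the prefix read so far is in $L$. If the machine is randomised, each verdict must be correct with probability at least $2/3$. The \emph{time} $T(n)$ is the maximum, over inputs of length $n$, of the expected number of steps up to the $n$-th verdict. The machine runs in \emph{real time} if it spends a bounded number of steps on each symbol.
\end{definition}

\begin{definition}\label{def:pm}
A \emph{pointer machine} has a finite program, finitely many pointer registers and data registers, and an initially empty store of nodes. Each node has one data field and a fixed number of pointer fields. In one step the machine may do one of the following:
\begin{itemize}
\item create a blank node, and make a register point to it;
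\item set a pointer register to $\bot$, copy it to another, or test two of them for equality;
\item load or store a field of the node to which a register points, using a register of the same kind as the field;
\item apply a function or a test to its data registers, where each instruction may use an arbitrary function or test;
\item toss a coin, read an input symbol, or output a verdict.
\end{itemize}
On inputs of length $n$, data registers and data fields hold $(\log n)^{O(1)}$ bits.
\end{definition}

Storage modification machines are, up to a constant factor in time, a special case. So are Lisp programs with mutation, pointer equality and word-sized integers, but without arrays. Some bound on the length of data words is needed, since otherwise a single register could hold the entire input.

\begin{definition}
An \emph{addition RAM} has a finite deterministic program, finitely many registers, and cells $\mathsf{mem}[0],\mathsf{mem}[1],\dots$, all holding natural numbers and initially zero. Its instructions, each of unit cost, are
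\[
X\gets\text{constant},\qquad X\gets Y+Z,\qquad X\gets\mathsf{mem}[Y],\qquad \mathsf{mem}[Y]\gets X,
\]
a jump conditional on $X=Y$, reading an input symbol, and outputting a verdict.
\end{definition}

By interleaving, an addition RAM may use any fixed number of arrays. Suppose that it runs in time $O(n)$ with numbers bounded by $n^{O(1)}$. A pointer machine can represent each number by a list of $O(\log n)$ bits, and the memory by a binary trie. This is the standard online simulation; it takes time $O(n\log n)$, and needs neither coins nor long data words.

\section{Illustrative Examples}\label{sec:examples}

Two unsuccessful attempts at a separation will explain the form of our language. They serve only as motivation.

\subsection{One Address, and Nested Addresses}

Suppose that the input gives a table of $2^w$ bits, and then a $w$-bit address whose entry is wanted. A pointer machine stores the table in a binary tree, and descends one level for each bit of the address. It finishes as soon as the RAM does. A language of this kind is decided by a scaffolding automaton in \cite[\S5.3]{LMR20}.

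So a short query should cause many accesses. Suppose then that there are $w$ tables, the $i$-th having $2^i$ bits, and that a query $a\in\ZO^w$ asks for the parity of the $w$ entries addressed by the non-empty prefixes of $a$. The RAM now makes $w$ accesses. But the pointer machine can place the $i$-th table on level $i$ of a single tree, and collect all the entries along one path. It succeeds because one address almost determines the next.

\subsection{A RAM for the Lag-Sum Language}

We therefore take the addresses from an arithmetic progression, so that any two are nearly independent. The tables will be stretches of the input of different ages.

\begin{definition}[Lag sums]
Let $w\ge1$. A \emph{value} is an element of the group $(\mathbb Z/2^w\mathbb Z)^{100}$, and a \emph{query} is a pair $q=(a,b)\in Q=[2^w)^2$. We write them with $100w$ and $2w$ bits, each number starting from its most significant bit. The \emph{offset} of $q$ at \emph{scale} $i\in\{1,\dots,w\}$ is
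\[
h_i(q)=\bigl(a+(w-i)b\bigr)\bmod 2^i.
\]
In \emph{round} $\tau=0,1,2,\dots$ we are given a query $q_\tau$ and a value $x_\tau$. The \emph{answer} for this round is the value
\begin{equation}\label{eq:answer}
y_\tau=\sum_{i=1}^{w}x_{\tau-2^{i+1}+h_i(q_\tau)},
\end{equation}
where $x_j=0$ for $j<0$.
\end{definition}

The index of the $i$-th term lies in the \emph{window} $W_i=\{\tau-2^{i+1},\dots,\tau-2^i-1\}$. For a given $\tau$, the windows are pairwise disjoint.

\begin{definition}
The language $\LS$ consists of the binary strings
\[
1^{2^w}0\;\;q_0x_0u_0\;\;q_1x_1u_1\;\cdots\;q_{\tau-1}x_{\tau-1}u_{\tau-1}\;\;q_\tau x_\tau u
\]
with $w\ge1$ and $\tau\ge0$, where the $q_j$ are queries, the $x_j$ are values, $|u_j|=100w$, $1\le|u|\le100w$, and the $|u|$-th bit of $y_\tau$ is $1$.
\end{definition}

The symbols of the $u_j$ are \emph{waiting symbols}, and their values are irrelevant. While an online machine reads $u_j$, its verdicts spell out $y_j$.

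\begin{theorem}\label{thm:ram}
An addition RAM decides $\LS$ in real time, using only numbers of size $O(n)$ on inputs of length $n$.
\end{theorem}

\begin{proof}
We replace the missing arithmetic by tables, a standard device (see \cite{GJ22}). For each of the initial $1$s, the machine fills in two more entries of each of the tables
\[
\pred[z]=z-1,\qquad \len[z]=\lfloor\log z\rfloor+1,\qquad \drop[z]=z-2^{\lfloor\log z\rfloor}\qquad(z\ge1),
\]
leaving $\len[0]=0$. It keeps the next power of two in a register, so that each entry follows from the previous one by a few additions and equality tests. It also tabulates the powers of two as it passes them. If the first $0$ comes after $m$ ones, the machine rejects from then on, unless $m\notin\{0,1\}$ and $\drop[m]=0$. In that case $m=2^w$ with $w=\pred[\len[m]]$, and the tables reach $2^{w+1}$.

Let $0\le\ell\le w$ and $z<2^{\ell+1}$. The bit of weight $2^\ell$ in $z$ is $1$ exactly when $\len[z]=\ell+1$. If so then $z\bmod2^\ell=\drop[z]$, and otherwise $z\bmod 2^\ell=z$. Hence this bit can be found and removed in constant time. In particular, two values can be added in constant time.

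Input numbers are assembled by doubling and adding, and positions within a round are tracked by counters. The value $x_j$ is stored at index $j+2^{w+1}$, in one array for each component. The lower indices hold zeros, as required for $j<0$.

After reading $q_\tau=(a,b)$, the machine runs a loop over $i=w,w-1,\dots,1$ which maintains
\[
h=h_i(q_\tau),\qquad b'=b\bmod2^i,\qquad f=2^{w+1}-2^{i+1}.
\]
Initially $(h,b',f)=(a,b,0)$. An iteration adds the value at index $\tau+f+h$, which is the $i$-th term of \eqref{eq:answer}, to a running sum. It then reduces $h$ and $b'$ modulo $2^{i-1}$, replaces $h$ by $(h+b')\bmod2^{i-1}$, and adds $2^i$ to $f$. This takes constant time, and one iteration is done for each of the first $w$ symbols of $x_\tau$.

For each waiting symbol, the machine removes the next bit of the sum and outputs it. At every other position it rejects. All numbers and addresses are $O(n)$, since $2^w\le n$ and $\tau\le n$.
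\end{proof}

The following lemma records all that the lower bound needs to know about the offsets.

\begin{lemma}\label{lem:pairs}
Let $q$ be uniform in $Q$. Then $h_i(q)$ is uniform in $[2^i)$, and for $i<j$ and any $z,z'$,
\[
\Pr[h_i(q)=z\text{ and }h_j(q)=z']\le w\,2^{-i-j}.
\]
\end{lemma}

\begin{proof}
For each fixed $b$, every offset is uniform over the choice of $a$. The two equations imply $(j-i)b\equiv z-z'\pmod{2^i}$. This congruence has at most $\gcd(j-i,2^i)\le w$ solutions modulo $2^i$, so it holds with probability at most $w2^{-i}$. For each such $b$, the second equation holds with probability $2^{-j}$.
\end{proof}

\paragraph{Conclusion.} A RAM spends $O(w)$ steps on a round. A pointer machine which looks up each term in a tree spends about $w^2$. We will see that no arrangement of its memory does much better.

\section{Rewritable Scaffolds}\label{sec:scaffolds}

In the scaffolds of \cite{LMR20}, labels come from a finite alphabet, edges point backwards in time, and nodes never change. We allow long labels, arbitrary edges and rewriting, and we let the algorithm see the names of the nodes. Two features remain: each node has boundedly many outgoing edges, and in each round the memory must be explored starting from one distinguished node. We charge only for the nodes read and written.

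\subsection{Formal Definition}

Throughout this section $d\ge2$ and $c\ge1$ are fixed integers, and asymptotic notation refers to $w\to\infty$. We consider the first $N=2^{w+2}$ rounds.

\begin{definition}[Rewritable scaffold]
Let $V$ be a set of $\lfloor2^{1.1w}\rfloor$ \emph{nodes}, one of which is the \emph{root}. A \emph{rewritable scaffold} assigns to each node a \emph{content}, consisting of a label of $w^c$ bits and a list of $d$ edges, each in $V\cup\{\bot\}$. A set $R\subseteq V$ is \emph{rooted} if it contains the root, and each of its nodes is reached from the root by a directed path inside $R$.
\end{definition}

\begin{definition}[Scaffold algorithm]\label{def:alg}
A \emph{$(d,c)$-scaffold algorithm} has a random seed $r$, independent of the input, and an initial rewritable scaffold which depends only on $r$. In round $\tau\in[N)$ it receives $(q_\tau,x_\tau)$ and proceeds as follows.
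\begin{itemize}
\item It \emph{reads} the root, and then further nodes, one at a time. Each must be the endpoint of an edge of a node already read in this round.
\item It then outputs a value $\hat y_\tau$, and \emph{writes} new contents into any nodes it chooses.
\end{itemize}
Every decision is an arbitrary function of $r,\tau,q_\tau,x_\tau$, and the names and contents of the nodes read so far in this round. The \emph{cost} of the round is the number of nodes read plus the number written.

The algorithm \emph{computes lag sums} if, on every input, each bit of each $\hat y_\tau$ differs from the corresponding bit of $y_\tau$ with probability at most $0.34$.
\end{definition}

Notice that the set of nodes read in a round is rooted, in the scaffold as it stood when the round began.

\subsection{Simulation of Pointer Machines}

An input which describes $N$ complete rounds has length
\[
n_w=2^w+1+202wN.
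\]

\begin{theorem}\label{thm:sim}
Suppose that a pointer machine decides $\LS$ online in time $T$. Then there are constants $d,c$ such that, for every sufficiently large $w$ with $T(n_w)\le n_w\log n_w$, some $(d,c)$-scaffold algorithm computes lag sums with expected total cost at most $4T(n_w)$ on every input.
\end{theorem}

\begin{proof}
We identify the nodes of the machine, in order of creation, with the non-root nodes of $V$. The edges of the root hold the pointer registers. Its label holds the program counter, the data registers, the number of nodes created, and a failure flag. As $\log n_w=O(w)$, everything fits for suitable $d$ and $c$. The seed supplies one infinite sequence of coins for the prefix $1^{2^w}0$, and one for each round.\footnote{We discard the seeds on which the machine fails to finish one of the finitely many inputs of length $n_w$. They have total probability zero.} The initial scaffold is the configuration after the verdict on this prefix.

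In round $\tau$, the algorithm reads the root and simulates the machine on $q_\tau x_\tau0^{100w}$, taking the last $100w$ verdicts as $\hat y_\tau$. It works on private copies of the nodes. A newly created node gets a blank private copy. When the machine accesses a field of a node which has no private copy, the algorithm reads that node and copies it.

This read is permitted. Indeed, by induction on the steps, each pointer in a register or private copy is either $\bot$, or a node created in this round, or the endpoint of an edge of a node already read. Equality of pointers is tested by comparing names. At the end of the round, the root and the private copies are written. Each step makes at most one new copy, so a round of $s$ steps costs at most $2s+2$. The expected total cost is at most $2T(n_w)+2N\le4T(n_w)$.

If the nodes of $V$ ever run out, in the prefix or later, the failure flag is set, and from then on the algorithm outputs $0$. This requires at least $|V|$ steps of the machine, so it has probability at most $T(n_w)/|V|=o(1)$. Each output bit is thus wrong with probability at most $1/3+o(1)\le0.34$.
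\end{proof}

\subsection{Neighbourhoods and Ties}

If a value were kept in a node of its own, that node would be read by few queries overall, but by all the queries which need the value. We take a weak form of this property as a definition. It makes sense whatever the nodes contain.

In this subsection we fix a rewritable scaffold and, for each $q\in Q$, a rooted set $R(q)$. Probabilities are over a uniform $q$.

\begin{definition}[Tie]\label{def:tie}
A node $u$ is \emph{popular} if $\Pr[u\in R(q)]>2^{-0.8w}$. For a scale $i$ and an offset $z\in[2^i)$, the node $u$ is \emph{tied to $(i,z)$} if it is not popular and
\[
\Pr[u\in R(q)\mid h_i(q)=z]\ge2^{-w/20}.
\]
A query $q$ is \emph{tied at scale $i$} if some node of $R(q)$ is tied to $(i,h_i(q))$.
\end{definition}

Call a scale \emph{large} if $0.9w\le i\le w$, and put $\rho=\lfloor w/(20\log d)\rfloor$. The next lemma says that each tie at a large scale costs about $\rho$ reads.

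\begin{lemma}\label{lem:ties}
For sufficiently large $w$, the expected number of large scales at which $q$ is tied is at most $2+\E|R(q)|/\rho$.
\end{lemma}

\begin{proof}
Let the \emph{neighbourhood} $B(v)$ be the set of nodes reachable from $v$ by a directed path of fewer than $\rho$ edges. Then $|B(v)|\le d^\rho\le2^{w/20}$.

Every rooted set $R$ is covered by at most $1+|R|/\rho$ neighbourhoods. To see this, take a spanning tree of $R$ directed away from the root. Some residue class modulo $\rho$ contains the depths of at most $|R|/\rho$ nodes. Mark these nodes and the root. Each node of $R$ is then fewer than $\rho$ edges below a marked node, possibly itself.

If a node $u$ is tied to $(i,z)$ for $m\ge1$ different offsets $z$, then
\[
m\,2^{-i}\,2^{-w/20}\le\Pr[u\in R(q)]\le2^{-0.8w},
\]
and so $m\le2^{w/4}$. Hence the set
\[
A_i(v)=\{z\in[2^i)\mid\text{some node of }B(v)\text{ is tied to }(i,z)\}
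\]
has at most $2^{0.3w}$ elements.

Call $q$ \emph{exceptional} if there are a node $v$ and large scales $i<j$ such that $h_i(q)\in A_i(v)$ and $h_j(q)\in A_j(v)$. By Lemma~\ref{lem:pairs} and a union bound over $v$, the two scales and the two offsets, this has probability at most
\[
2^{1.1w}\cdot w^2\cdot2^{0.6w}\cdot w\,2^{-1.8w}=w^3\,2^{-0.1w}.
\]

Suppose that $q$ is not exceptional, and cover $R(q)$ as above. If $q$ is tied at a large scale $i$, then $h_i(q)\in A_i(v)$ for some $B(v)$ in the cover, and each $v$ can serve in this way for only one large scale. So $q$ is tied at no more than $1+|R(q)|/\rho$ large scales. The exceptional queries add at most $w^42^{-0.1w}\le1$ to the expectation.
\end{proof}

\subsection{A Lower Bound for Lag Sums}

We can now prove our main result.

\begin{theorem}\label{thm:main}
Let $w$ be sufficiently large, and put
\[
g=\lceil(c+3)\log w\rceil,\qquad t=\frac{w^2}{10^6g^2}.
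\]
Every $(d,c)$-scaffold algorithm which computes lag sums has expected total cost greater than $Nt$ on a uniformly random input.
\end{theorem}

The idea is as follows. If the algorithm is cheap, then at a typical scale its queries are not tied, and they read few nodes whose age matches that scale. With no ties, each value in the window can be obtained in many ways, using disjoint sets of such nodes. A sparse random sample of the nodes then preserves at least one of these ways, for a constant fraction of the values. But the sample is too small to determine that many values.

\begin{proof}
Suppose that the expected total cost is at most $Nt$. Let $I$ be the set of large scales which are multiples of $g$, so that $|I|\ge w/(20g)$, and put $k=w/(40g)$.

\paragraph{Choosing a round and a scale.}
Choose independently the seed $r$, a uniform input, a uniform round $\tau\in\{N/2,\dots,N-1\}$, and a uniform scale $i\in I$. Since $\tau\ge2^{w+1}$, all the windows consist of non-negative indices.

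The \emph{history} consists of $r$, $\tau$, the inputs of the earlier rounds, and $x_\tau$. It determines the scaffold $M$ at the start of round $\tau$. For each $q\in Q$, it also determines the set $R(q)$ which would be read, the output $\hat y(q)$, and the correct answer $y(q)$, if $q_\tau$ were $q$. We apply Definition~\ref{def:tie} to this family of sets, and write $P$ for the set of popular nodes. The actual query $q=q_\tau$ is uniform, and independent of the history and of $i$.

The \emph{age} of a node is $\tau-j$, where $j$ is the last round before $\tau$ in which it was written; it is infinite if there is no such round. Let
\[
Y_i=\{u\mid\operatorname{age}(u)\le2^{i+1-g}\},\qquad
C_i=\{u\mid2^{i+1-g}<\operatorname{age}(u)\le2^{i+1}\}.
\]
The sets $C_i$, for $i\in I$, are pairwise disjoint.

\begin{claim}\label{claim:typical}
With probability at least $1/8$, all of the following hold:
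\begin{enumerate}
\item[(a)] $|P|\le w^22^{0.8w}$, \ $|C_i|\le w^22^i$, \ and \ $|Y_i|\le w^22^{i-g}$;
\item[(b)] $q$ is not tied at scale $i$;
\item[(c)] $|R(q)\cap C_i|\le k$;
\item[(d)] $\hat y(q)$ and $y(q)$ differ in at most $40w$ bits.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the claim]
Any given round equals $\tau$ with probability at most $2/N$, so $\E|R(q)|\le2t$. It is one of the $\ell$ rounds before $\tau$ with probability at most $2\ell/N$, so the expected number of nodes of age at most $\ell$ is at most $2t\ell$.

For every history we have $|P|\le2^{0.8w}\E_q|R(q)|$, and hence $\E|P|\le2t\,2^{0.8w}$. For every fixed $i$ we have $\E|C_i|\le4t\,2^i$ and $\E|Y_i|\le4t\,2^{i-g}$. By Markov's inequality, (a) fails with probability at most $10t/w^2=o(1)$.

By Lemma~\ref{lem:ties}, averaged over histories, (b) fails with probability at most
\[
\frac{2+2t/\rho}{|I|}=O\Bigl(\frac gw+\frac1g\Bigr)=o(1).
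\]
As the sets $C_i$ are disjoint, $\E|R(q)\cap C_i|\le2t/|I|$. So (c) fails with probability at most $2t/(|I|k)\le1600\,tg^2/w^2=0.0016$.

Finally, the expected number of wrong bits is at most $34w$, so (d) fails with probability at most $0.85$. The four bounds sum to less than $7/8$.
\end{proof}

Let $X=(x_j)_{j\in W_i}$. By averaging, we may fix $i$ and all of the history except $X$, so that (a)--(d) still hold with probability at least $1/8$ over $X$ and $q$. We refer to these choices as the \emph{fixed data}. Given them, $X$ is a uniform string of $100w\,2^i$ bits, independent of $q$.

For a given $X$, call a query \emph{good} if it satisfies (b), (c) and (d). Call $X$ \emph{typical} if (a) holds and at least $1/16$ of the queries are good. At least $1/16$ of all $X$ are typical.

\paragraph{Sampling the nodes.}
Fix a typical $X$. The sets $Q_z=\{q\in Q\mid h_i(q)=z\}$, for $z\in[2^i)$, have equal sizes. Call $z$ \emph{rich} if at least $1/32$ of the queries in $Q_z$ are good. Then there are at least $m=2^i/32$ rich offsets. For a query $q$, write
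\[
K(q)=(R(q)\cap C_i)\setminus P.
\]

\begin{claim}\label{claim:sample}
There is a set $S\subseteq C_i$, with $|S|\le2w^22^{i-g}$, such that for every rich $z$ some good query $q\in Q_z$ has $K(q)\subseteq S$.
\end{claim}

\begin{proof}[Proof of the claim]
Put each node of $C_i$ into $S$ independently with probability $2^{-g}$. By (a) and Markov's inequality, the size bound holds with probability at least $1/2$.

Let $z$ be rich. If some good query in $Q_z$ has empty $K(q)$, the requirement for $z$ always holds. Otherwise, take a maximal family of good queries in $Q_z$ whose sets $K(q)$ are pairwise disjoint. Let $J$ be the size of the family, and $U$ the union of these sets. By (c), $|U|\le Jk$. By maximality, every good query in $Q_z$ reads a node of $U$.

The nodes of $U$ are not popular, and by (b) they are not tied to $(i,z)$. So each is read by less than a $2^{-w/20}$ fraction of $Q_z$. It follows that
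\[
Jk\,2^{-w/20}\ge1/32.
\]
Each of the $J$ disjoint sets lies inside $S$ with probability at least $2^{-gk}=2^{-w/40}$, and these events are independent. The probability that none occurs is at most
\[
\exp\bigl(-J2^{-w/40}\bigr)\le\exp\bigl(-2^{w/40}/(32k)\bigr).
\]
Summed over at most $2^w$ rich offsets, this is $o(1)$. So a suitable $S$ exists.
\end{proof}

\paragraph{Encoding the window.}
For each typical $X$, choose such a set $S$, and let $D=S\cup Y_i\cup P$. Since $0.8w\le i-g$, we have $|D|\le4w^22^{i-g}$. Choose also $m$ good queries with distinct offsets at scale $i$, each having $K(q)\subseteq S$. We encode $X$ by four fields of fixed length.
\begin{enumerate}
\item The name of each node of $D$, with its content in $M$, padded with blank records to $4w^22^{i-g}$ records. A record takes $w^c+O(w)\le w^{c+1}$ bits. As $2^g\ge w^{c+3}$, the field takes at most $4\cdot2^i$ bits.
\item The $m$ chosen queries, with $2w$ bits for each.
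\item For each chosen query, the set of positions at which $\hat y(q)$ and $y(q)$ differ. By Hoeffding's inequality, the number of sets of at most $40w$ out of $100w$ positions is at most $2^{100w}\exp(-2w)\le2^{97.2w}$. So each takes $\lceil97.2w\rceil\le97.5w$ bits.
\item The values of the window at the remaining $2^i-m$ offsets, in order, with $100w$ bits for each.
\end{enumerate}

\begin{claim}\label{claim:decode}
The encoding and the fixed data determine $X$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $M_0$ be the scaffold at the start of round $\tau-2^{i+1}$. No value of $X$ has arrived by then, so the fixed data determine $M_0$. Overwrite it with the records of the first field, and call the result $M'$.

Let $q$ be a chosen query and $u\in R(q)$. We check that $u$ has the same content in $M$ and in $M'$. This is clear if $u\in D$. If $u\notin D$, then $u\notin Y_i$; and also $u\notin C_i$, because $R(q)\cap C_i\subseteq P\cup K(q)\subseteq D$. So the age of $u$ exceeds $2^{i+1}$, and its content in both $M$ and $M'$ is its content in $M_0$.

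By induction on the reads, round $\tau$ with query $q$ proceeds on $M'$ exactly as it does on $M$. Running it, we obtain $\hat y(q)$, and the third field turns this into $y(q)$. The terms of \eqref{eq:answer} at scales other than $i$ lie outside $W_i$, so they are among the fixed data. Subtracting them leaves $x_{\tau-2^{i+1}+h_i(q)}$. This recovers $m$ distinct entries of $X$, and the fourth field gives the others.
\end{proof}

The length of the encoding is at most
\[
4\cdot2^i+99.5\,wm+100w(2^i-m)=100w\,2^i-2^i\Bigl(\frac w{64}-4\Bigr),
\]
which is less than $100w\,2^i-4$ for large $w$. But there are at least $2^{100w2^i-4}$ typical $X$, and by Claim~\ref{claim:decode} their encodings are distinct. This contradiction proves the theorem.
\end{proof}

\section{Applications}\label{sec:applications}

We now translate Theorem~\ref{thm:main} back into statements about machines.

\subsection{RAMs vs.\ Online Pointer Machines}

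\begin{theorem}\label{thm:sep}
The language $\LS$ is decided in real time by an addition RAM whose numbers are $O(n)$, and online in time $O(n\log n)$ by a storage modification machine. Every pointer machine which decides it online, deterministic or randomised, takes time
\[
T(n)=\Omega\!\left(\frac{n\log n}{(\log\log n)^2}\right).
\]
\end{theorem}

\begin{proof}
The upper bounds are Theorem~\ref{thm:ram} and the simulation recalled in Section~\ref{sec:prelim}. For every large $w$, either $T(n_w)>n_w\log n_w$, or Theorems~\ref{thm:sim} and~\ref{thm:main} give
\[
4T(n_w)>Nt=\Omega\bigl(Nw^2/(\log w)^2\bigr).
\]
Since $n_w=\Theta(wN)$ and $w=\Theta(\log n_w)$, the bound holds at the lengths $n_w$. It extends to all large $n$, because $T$ is non-decreasing and $n_{w+1}\le4n_w$.
\end{proof}

A factor of $(\log\log n)^2$ remains between the two bounds. In the proof, one factor of $g$ is lost by spacing out the scales in $I$, and another by sampling at rate $2^{-g}$. We do not know whether either loss can be avoided. The proof also needs each answer to be given before the next query is seen, and so it gives no bound for offline machines.

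\subsection{Addition vs.\ Successor}

A \emph{successor RAM} is an addition RAM in which $X\gets Y+Z$ is replaced by the instructions $X\gets Y$ and $X\gets Y+1$. Sch\"onhage \cite{Sch80} proved that successor RAMs and storage modification machines simulate each other \emph{in real time}. This means that the simulating machine performs the same input and output operations, and that the number of steps between consecutive ones grows by at most a constant factor.

\begin{corollary}
Neither storage modification machines nor successor RAMs can simulate addition RAMs in real time. Indeed, some language is decided in real time by an addition RAM with words of $\log n+O(1)$ bits, and is not decided online in time $o(n\log n/(\log\log n)^2)$ by any machine of these two kinds.
\end{corollary}

\begin{proof}
Take $\LS$. Storage modification machines are pointer machines, so Theorem~\ref{thm:sep} applies to them. By Sch\"onhage's simulation it applies to successor RAMs.
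\end{proof}

\subsection{Machines Which Answer Only Once}

Real-time recognition is sometimes defined with an end marker, after which the machine gives its only verdict. Say that such a machine has \emph{delay} $\delta(n)$ if this is the largest number of consecutive steps it can make, on inputs of length at most $n$, without reading a symbol or giving its verdict.

\begin{corollary}
Every pointer machine which decides $\LS$ with an end marker, with error probability at most $1/3$, has delay $\Omega(\log n/(\log\log n)^2)$.
\end{corollary}

\begin{proof}
We modify the simulation of Theorem~\ref{thm:sim}. A round now begins when the machine is about to read the first symbol of its query. Whenever the machine is about to read the symbol following a waiting symbol, the scaffold algorithm duplicates its private copies and registers. It feeds the end marker to the duplicate, records the verdict, and discards the duplicate. The reads made on behalf of the duplicate are permitted, for the same reason as before. The recorded verdicts form $\hat y_\tau$.

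In total $O(n_w(\delta(n_w)+1))$ steps are simulated. The proofs of Theorems~\ref{thm:sim} and~\ref{thm:sep} now apply with this quantity in place of $T(n_w)$.
\end{proof}

\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{99}

\bibitem{BA95}
A.~M. Ben-Amram, What is a ``pointer machine''?, SIGACT News 26(2) (1995) 88--95.

\bibitem{BG92}
A.~M. Ben-Amram, Z.~Galil, On pointers versus addresses, Journal of the ACM 39(3) (1992) 617--648.

\bibitem{Cha90}
B.~Chazelle, Lower bounds for orthogonal range searching: I. The reporting case, Journal of the ACM 37(2) (1990) 200--212.

\bibitem{CR73}
S.~A. Cook, R.~A. Reckhow, Time bounded random access machines, Journal of Computer and System Sciences 7 (1973) 354--375.

\bibitem{FS89}
M.~L. Fredman, M.~E. Saks, The cell probe complexity of dynamic data structures, in: Proceedings of STOC, 1989, pp.~345--354.

\bibitem{GJ22}
\'E.~Grandjean, L.~Jachiet, Which arithmetic operations can be performed in constant time in the RAM model with addition?, arXiv:2206.13851 (2022).

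\bibitem{Gri76}
D.~Yu. Grigoriev, Kolmogorov algorithms are stronger than Turing machines, Zapiski Nauchnykh Seminarov LOMI 60 (1976) 29--37.

\bibitem{HT84}
D.~Harel, R.~E. Tarjan, Fast algorithms for finding nearest common ancestors, SIAM Journal on Computing 13(2) (1984) 338--355.

\bibitem{KT00}
J.~Katz, L.~Trevisan, On the efficiency of local decoding procedures for error-correcting codes, in: Proceedings of STOC, 2000, pp.~80--86.

\bibitem{KP26}
J.~Kim, J.~Park, Separating parsing expression grammars using cell-probe lower bounds, arXiv:2608.29592 (2026).

\bibitem{Ko26}
Y.~K. Ko, An $\Omega((\log n/\log\log n)^2)$ cell-probe lower bound for dynamic Boolean data structures, arXiv:2603.25914 (2026).

\bibitem{KU58}
A.~N. Kolmogorov, V.~A. Uspensky, On the definition of an algorithm, Uspekhi Matematicheskikh Nauk 13(4) (1958) 3--28.

\bibitem{Lar12}
K.~G. Larsen, The cell probe complexity of dynamic range counting, in: Proceedings of STOC, 2012, pp.~85--94.

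\bibitem{LMR20}
B.~Loff, N.~Moreira, R.~Reis, The computational power of parsing expression grammars, Journal of Computer and System Sciences 111 (2020) 1--21.

\bibitem{PTW10}
R.~Panigrahy, K.~Talwar, U.~Wieder, Lower bounds on near neighbor search via metric expansion, in: Proceedings of FOCS, 2010, pp.~805--814.

\bibitem{Sch80}
A.~Sch\"onhage, Storage modification machines, SIAM Journal on Computing 9(3) (1980) 490--508.

\bibitem{Tar79}
R.~E. Tarjan, A class of algorithms which require nonlinear time to maintain disjoint sets, Journal of Computer and System Sciences 18(2) (1979) 110--127.

\end{thebibliography}

\end{document}
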